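\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Hyperbolic components and rational maps]{Hyperbolic components and rational maps\\ with one free critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a one-parameter family of rational maps in which one simple critical point is free and all the others fall into superattracting cycles. We show that in any such family, of any degree, every bounded hyperbolic component has locally connected boundary. In particular, this holds on the curves ${\rm Per}_n(0)$ of quadratic rational maps.
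\end{abstract}

\maketitle

\section{Main Theorem}

Spaces of rational maps are usually explored through the curves on which all critical orbits but one are prescribed. A basic question about such a curve is whether its hyperbolic components have locally connected boundaries.

For polynomials much is known. Faught \cite{F} and Roesch \cite{R} proved that the bounded hyperbolic components on Milnor's cubic curve $\mathcal S_1$ are Jordan disks, and Wang \cite{W} did so for every $\mathcal S_p$. For polynomial families of higher dimension see \cite{CWY,GWW,GP}. Local connectivity can fail for rational maps once there are several parameters \cite{M}.

For one-parameter families of rational maps, the question has been answered where rays can be assembled into an explicit puzzle, notably for McMullen maps \cite{QRWY} and cubic Newton maps \cite{RWY}. The difficulty in general is already visible on the curves ${\rm Per}_n(0)$ of quadratic rational maps with a marked critical point of period $n$. Puzzles are available for $n=2$, see \cite{T1,AY}. For arbitrary $n$, Rees \cite{Re} constructed Markov partitions that persist near certain hyperbolic components. Timorin \cite{T2} and Mashanova--Timorin \cite{MT} described the maps on the boundary of a capture component, away from the boundaries of the bitransitive components.

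Here we treat all such curves at once.

\begin{defi}\label{family}
A holomorphic family $(f_\lambda)$ of rational maps of degree at least two, over a connected Riemann surface $\Lambda$, has \emph{one free critical point} if its members are not all conformally conjugate and the following holds. There are a point $c_\lambda$ moving holomorphically, and a finite forward invariant set $\Pi_\lambda$ moving holomorphically without collisions, such that the critical divisor of $f_\lambda$ is
$$[c_\lambda]+\sum_{a\in\Pi}m_a[a_\lambda],$$
where the $m_a\geq0$ are constants and each cycle in $\Pi$ has a point with $m_a>0$.
\end{defi}

A hyperbolic component is \emph{bounded} if it is relatively compact in $\Lambda$.

\begin{thm}\label{main}
In any family of rational maps with one free critical point, every bounded hyperbolic component has locally connected boundary.
\end{thm}

\begin{cor}
For every $n$, every bounded hyperbolic component on ${\rm Per}_n(0)$ has locally connected boundary.
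\end{cor}

Theorem \ref{limit} below is more precise. When $c$ is attracted to $\Pi$, the B\"ottcher parameterization extends continuously to the boundary, and no boundary map has an irrationally indifferent cycle. We make no claim that this extension is injective. We also do not treat unbounded components, among which is the complement of the Mandelbrot set.

The proof in \cite{W} starts from a puzzle for the boundary map. In our setting almost nothing is known about that map in advance. We therefore build the puzzle \emph{inside} the hyperbolic component, and prove that it does not degenerate on the way to the boundary. The proof is organized as follows.

Section \ref{s2} parameterizes the components and divides the parameter angles into periodic and non-periodic ones. Sections \ref{s3}--\ref{s6} deal with non-periodic angles.

In Section \ref{s3}, the passage to the boundary is described as a surgery along disjoint arcs; these are the arcs of Timorin's regluing \cite{T2}. We show that the critical orbit closure remains expansive when the arcs are collapsed. Section \ref{s4} uses this to produce a puzzle, by a variant of Rivera-Letelier's construction of nice sets \cite{RL}.

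Section \ref{s5} contains the main estimate. An inequality in the spirit of Schramm's transboundary extremal length \cite{Sc} shows that if the top annulus of the puzzle degenerates, then the deep annuli degenerate at least as fast, up to a fixed factor. The Covering Lemma of Kahn and Lyubich shows that this is impossible. Section \ref{s6} concludes by the rigidity of box mappings.

Section \ref{s7} treats periodic angles, by confining the internal rays during parabolic implosion.

\section{Hyperbolic components}\label{s2}

Fix a bounded hyperbolic component $\HH$ with $\partial\HH\neq\emptyset$. We often omit the subscript $\lambda$, and write $v=f(c)$. There are three types.

\smallskip
\textbf{Type AB.} $c$ lies in the immediate basin of a cycle $\CC\subset\Pi$.

\textbf{Type C.} $c$ lies in the basin of a cycle $\CC\subset \Pi$, but not in its immediate basin.

\textbf{Type D.} $c$ is attracted by a cycle outside $\Pi$.
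\smallskip

In Type D, let $k$ be the period of that cycle. The parameters where $f^k$ has an indifferent fixed point form a locally finite graph with real analytic edges, and $\HH$ is a component of its complement. So $\partial\HH$ is a finite graph. From now on $\HH$ is of Type AB or C.

Let $p$ be the period of $\CC$ and $b=\prod_{a\in\CC}(m_a+1)$. Outside the discrete set of parameters where $c\in\CC$, there are B\"ottcher coordinates $\phi_a$ at the points $a\in\CC$ with $\phi_{f(a)}\circ f=\phi_a^{m_a+1}$. They are unique up to $(b-1)$-th roots of unity. Suitable constant multiples of the functions $-\log|\phi_a|$ extend to a function $G>0$ on the basin, with $G\circ f=b^{1/p}G$. We call $G(z)$ the \emph{level} of $z$. If $G(c)<\infty$, the critical points of $G$ are the iterated preimages of $c$; we call them \emph{saddles}.

A \emph{ray} is a descending gradient line of $G$ starting at a point of $\CC$. Its angle belongs to $\mathbb T=\CC\times\mathbb R/\mathbb Z$, on which $f$ induces a map $\tau$; the iterate $\tau^p$ is multiplication by $b$.

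If no ray meets a saddle, the $\phi_a$ extend conformally to the whole immediate basin. So in Type AB some ray meets a saddle, and a forward image of it runs into $c$. Let $k\geq1$ be minimal with $f^k(c)$ in the immediate basin. In both types $f^k(c)$ lies on a ray, so its B\"ottcher coordinate $\Phi(\lambda)$ is defined.

\begin{lem}\label{param}
The map $\Phi^{b-1}:\HH\to\mathbb D$ is holomorphic and proper. In Type AB, exactly one ray runs into $c$.
\end{lem}

\begin{proof}
The singularities of $\Phi^{b-1}$ are removable. At a parameter of $\partial \HH$, the point $c$ is not in the basin. Hence for nearby parameters the maps $\phi_a^{-1}$ extend to any given compact subdisk of $\mathbb D$ and converge there. This gives properness.

It follows that $\HH$ contains a postcritically finite map, so all Julia sets in $\HH$ are connected. Two rays running into $c$ would form a Jordan curve on which $G\geq G(c)$, with points of lower level on both sides. By the minimum principle, both sides would meet the Julia set.
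\end{proof}

For small $s_0$, the set $\{|\Phi|>e^{-s_0}\}$ is thus a finite union of annuli. Parameterize the universal cover of one of them by
$$\lambda=\lambda(t,s),\qquad \Phi(\lambda)=e^{-s+2\pi it},\qquad t\in\mathbb R,\quad 0<s<s_0 .$$
We call $t$ \emph{periodic} if $\HH$ is of Type AB and the ray running into $c$ has a $\tau$-periodic angle.

\begin{thm}\label{limit}
For every $t_0$, the point $\lambda(t,s)$ has a limit $\lambda_0$ as $(t,s)\to(t_0,0)$. If $t_0$ is periodic, then $f_{\lambda_0}$ has a parabolic cycle. Otherwise all its cycles outside $\Pi$ are repelling.
\end{thm}

This makes $\partial\HH$ a finite union of continuous images of circles, and so implies Theorem \ref{main}.

\section{Dynamical rays}\label{s3}

Until the end of Section \ref{s6}, the angle $t_0$ is not periodic. Fix a \emph{base map} $f=f_{\lambda(t_0,s_*)}$, with Julia set $J$.

A \emph{pullback} of generation $n$ of a connected set is a component of its preimage under $f^n$. It is \emph{proper} if $n\geq1$. Since $v$ is the only critical value outside $\Pi$, the pullbacks of a Jordan disk whose closure avoids $\Pi$ are disks. By hyperbolicity they have bounded degree and accumulate only on $J$. Their diameters decay exponentially and are square summable.

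\subsection{Leaves}
The descending gradient line $\gamma$ from $v$ meets no saddle, because $t_0$ is not periodic. We include in $\gamma$ its landing point $y\in J$, and put $y_n=f^n(y)$. The component $L$ of $f^{-1}(\gamma)$ through $c$ is an arc with ends $x^+,x^-\in J$. It contains no postcritical point. Its pullbacks are arcs, called \emph{leaves}, and each contains one saddle.

In this section a ray that reaches a saddle is continued along either half of the leaf. All rays then land. Parameterized by the level, they form a compact space of paths.

\begin{lem}\label{rays}
\begin{enumerate}
\item Rays with different angles meet at most at their ends. Different rays with the same angle land at the two ends of a leaf.
\item There is $\delta>0$ with this property: if two different rays land at the same point, then the angles of their $n$-th images are at least $\delta$ apart for all large $n$.
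\item $f^n(L)\cap L=\emptyset$ for $n\geq1$. Thus the leaves are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
Two rays can merge only at a saddle, which Lemma \ref{param} forbids. This gives (1).

Different rays with a common landing point have different images, as $f$ is locally injective on $J$. By (1), these images have different angles. By compactness, a definite difference of angles therefore stays definite after one step. A small difference is expanded by $\tau$ until it is definite. This gives (2), and shows that only finitely many rays land at any point.

The arcs $f^n(L)$ and $L$ do not meet in the Fatou set, since the former lies on a full gradient line without saddles. If they meet in $J$, then $x^+$ or $x^-$ is periodic. By finiteness, the germ of $L$ at this point is preperiodic, and by local injectivity it is periodic. Then some $f^n(L)$ does meet $L$ in the Fatou set, a contradiction.
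\end{proof}

Let $\bar J$ be obtained from $J$ by identifying the two ends of each leaf. It is compact and metrizable; fix a metric $\bar d$. Landing defines a continuous map $\mathbb T\to\bar J$.

Suppose two rays land at the same point of $\bar J$ and their images have the same angle. If they land at the same point of $J$, they coincide by the proof of (2). If they land at the ends of a leaf other than $L$, then both pass through its saddle, and they have the same angle by (1). Say that two points \emph{straddle} $L$ if one lies in a fixed small neighborhood of $x^+$ and the other in one of $x^-$. Compactness gives:

\smallskip
\noindent$(\star)$ \emph{Suppose the landing points of two rays are sufficiently $\bar d$-close and do not straddle $L$, and the angles of their images bound a sufficiently short arc. Then their own angles bound a $\tau$-preimage of that arc.}

\subsection{Surgery along the leaves}
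A \emph{sector} is a set $\Sigma=\{|t-t_0|<\eps,\ 0<s\leq s_*\}$. We write $\lambda\in\Sigma$ for $\lambda=\lambda(t,s)$ with $(t,s)\in \Sigma$. Until Lemma \ref{motion} we consider only non-periodic values of $t$, which are dense.

\begin{lem}\label{surgery}
For every neighborhood $N$ of $L$, there are a sector $\Sigma$ and quasiconformal homeomorphisms $h_\lambda$ of the sphere, $\lambda\in\Sigma$, such that:
\begin{enumerate}
\item $h_\lambda\circ f=f_\lambda\circ h_\lambda$ outside $N$ and on $J$.
\item On the set of points whose orbits avoid $N$, we have $\bar\partial h_\lambda=0$ a.e. There $h_\lambda$ is given by analytic continuation from the base, first in $t$ and then in $s$, and it preserves B\"ottcher coordinates.
\item For each $j\geq0$, the set $h_\lambda^{-1}(f_\lambda^j(\gamma_\lambda))$ tends to $\{y_j\}$ as $(t,s)\to(t_0,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a thin rectangle $\Omega$ around a compact segment $\{t\}\times[s,s_*]$. For parameters in $\Omega$, let $T\ni v$ be the corresponding rectangle in the coordinate $\phi_a\circ f^{k-1}$. If $\Omega$ is thin enough, then $T$ is well defined and its closure is disjoint from its forward images. Call the component of $f^{-1}(T)$ containing $c$ the \emph{tube}.

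Pull back the B\"ottcher motion near the cycles of $\Pi$ to all Fatou points whose orbits avoid the tube. No branching occurs, because $c$ is avoided. Extend this holomorphic motion to $J$ by the $\lambda$-lemma, to the tube by \cite{Sl}, and to the pullbacks of the tube by lifting. We obtain a holomorphic motion of the sphere over $\Omega$.

Apply this first to a tiny square around $(t_0,s_*)$, and then to the segment at $t$. Let $h_\lambda$ be the composition. By hyperbolicity, the arc $\gamma$ for $(t,s_*)$ converges to that for $(t_0,s_*)$ as $t\to t_0$. So both tubes lie in $N$, and (1) and (2) follow.

In the second motion, the points of $f^j(\gamma)$ follow their gradient line, except inside pullbacks of the tube. As $f^j(\gamma)$ meets no leaf, the pullbacks it meets are arbitrarily small when the tube is thin. Taking thinner tubes as $s\to0$ gives (3).
\end{proof}

We may \emph{lower the base}, that is, decrease $s_*$. Sets transported by $h_\lambda$ keep their names. For $t$ close to $t_0$, the continuations from two bases are compatible, as one sees in a thin rectangle joining the bases.

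\subsection{Expansivity}
We are in the \emph{recurrent case} if the orbit of $y$ accumulates on $x^+$ or $x^-$. Assume this until the end of Section \ref{s4}. Then $y$ is recurrent, and it is not periodic by Lemma \ref{rays}(3).

This case does not occur in Type C. Indeed, suppose $q$ rays land at an end $x$ of $L$ on which the orbit accumulates. Together with $L$ they give $q+1$ rays at $f^n(x)$, which are $\delta$-separated for large $n$. In the limit we get $q+1$ rays at $x$.

Let $A_1\supset\gamma,A_2,\dots,A_q$ be the rays landing at $y$. The same count shows that exactly $q$ rays land at each $y_n$. Let $\xi_n$ be the unordered tuple of these rays, and let $X$ be the closure of $\{\xi_n\}$.

A tuple $\xi\in X$ landing near $y$ has exactly one ray close to each $A_i$. Label this ray by $i$ and denote its angle by $\theta_i(\xi)$. Suppose two such tuples land at different points of $\bar J$. Their $i$-th and $j$-th rays, cut at a fixed level, form two disjoint crosscuts of a thin quadrilateral along $A_i\cup A_j$. Therefore
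\begin{equation}\label{sign}
\big(\theta_i(\xi)-\theta_i(\xi')\big)\big(\theta_j(\xi)-\theta_j(\xi')\big)<0\qquad(i\neq j).
\end{equation}
In particular $q\leq2$. We order the tuples near $\xi_0$ by $\theta_1$. Define a pseudometric $d_X$ on $X$ as the distance between angles if $q=1$, and as the $\bar d$-distance between landing points if $q=2$.

\begin{pro}\label{expansive}
There is $\eps_0>0$ such that, if $d_X(f^n\xi,f^n\xi')\leq\eps_0$ for all $n\geq0$, then $d_X(\xi,\xi')=0$.
\end{pro}

\begin{proof}
This is clear for $q=1$, so let $q=2$. For two close orbits in $X$, call $n$ a \emph{switch time} if their landing points straddle $L$ at time $n-1$. At a switch time both tuples land near $y$. Moreover $\xi_0$ lies weakly between them, since the preimages of their first rays pass on opposite sides of $c$.

By $(\star)$, a short arc between angles of the two tuples can be followed backward to the previous switch time. There we may pass to the other label by \eqref{sign}. Hence:

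\smallskip
\noindent(M) \emph{If two orbits stay close during $[0,N]$ and are near $\xi_0$ at times $0$ and $N$, then $f^N$ either keeps the labels of both and preserves their order, or exchanges the labels of both and reverses their order.}
\smallskip

\emph{Case 1: there are finitely many switch times.} Let $n_0$ be the last one, or $0$ if there is none. Points that are $\bar d$-close but not close in $J$ are near the ends of a leaf of bounded generation, so they straddle $L$ later. Thus from time $n_0$ on, the landing points stay close in $J$. As $f$ is expanding, they coincide at time $n_0$.

If $n_0>0$, the two tuples lie on opposite sides of $A_1\cup A_2$, so both equal $\xi_0$. At time $n_0-1$ they land at $x^\pm$ and share an angle. By $(\star)$ they share an angle back to the previous switch time. There both would equal $\xi_0$, and $y$ would be mapped to $x^\pm$. So there is no previous switch time, and $d_X(\xi,\xi')=0$.

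\emph{Case 2: there are infinitely many switch times $n_1<n_2<\cdots$.} At each of them the angles differ, for otherwise both tuples equal $\xi_0$ and never straddle $L$ again. Follow the arc between the first angles at time $n_{k+1}$ back to time $n_k$. If it were always the arc between the first angles, these short arcs would grow exponentially. So for some $k$ it is the arc between the second angles, which contains $\theta_2(\xi_0)$.

Put $N=n_{k+1}-n_k$. Then $\xi_N$ is near $\xi_0$, the map $f^N$ exchanges the labels of $\xi_0$, and both $\xi_0$ and $\xi_N$ lie between our two tuples at time $n_{k+1}$. A tuple $\xi_j$ lying between them at one switch time has an angle in the short arc leading to the next. So it stays close to them, and again lies between them. It follows that $\xi_j$ and $\xi_{j+N}$ are close for all $j$.

Let $a_j=\theta_1(\xi_{jN})$. As long as the $\xi_{jN}$ are near $\xi_0$, statement (M) shows that $a_{j+1}-a_j$ and $a_{j+2}-a_j$ both alternate in sign. The intervals with ends $a_j,a_{j+1}$ are therefore nested. If they decrease, the tuples stay near $\xi_0$. If they increase, then $\xi_0$ lies between two consecutive tuples, which are close to each other, and again they stay near $\xi_0$. Thus $(a_{2j})$ is monotone and converges. This makes the $\omega$-limit set of $y$ finite, a contradiction.
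\end{proof}

Let $\nu(\xi,\xi')$ be the first time at which the two orbits are more than $\eps_0$ apart. By compactness there is $n_*$ such that $\nu\geq n_*$ implies $d_X\leq\eps_0/2$. Hence
\begin{equation}\label{ultra}
\nu(\xi,\xi'')\geq\min\{\nu(\xi,\xi'),\nu(\xi',\xi'')\}-n_* .
\end{equation}
Put $\nu_j=\nu(\xi_0,\xi_j)$. It is finite for $j\geq1$, and it is large when $y_j$ is close to $y$.

\section{Construction of puzzles}\label{s4}

Fix a thin Jordan disk $D_0\supset L$ whose closure avoids the postcritical set and $\Pi$. By Lemma \ref{rays}(3), we may assume that every inverse branch $g\neq{\rm id}$ on $D_0$ whose image meets $D_0$ is a strong contraction. We may also assume that
\begin{equation}\label{close}
d_X(\xi_i,\xi_j)\leq\eps_0\quad\text{whenever $y_i,y_j$ lie in one pullback of }D_0 .
\end{equation}
For $q=2$ this is clear. For $q=1$, a ray $\xi_i$ landing in $D_0$ has its image close to $A_1$, so its angle is close to that of the ray running into $c$. One then goes backward by $(\star)$.

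A domain $V$ is \emph{nice} if $f^n(\partial V)\cap V=\emptyset$ for all $n\geq1$, and \emph{strictly nice} if these sets avoid $\overline V$. Pullbacks of a nice domain are nested or disjoint.

\begin{pro}\label{nice}
There is a nice Jordan disk $V$ with $L\subset V\subset D_0$.
\end{pro}

\begin{proof}
\emph{Step 1. We find a compact neighborhood $K$ of $L$ that contains each of its pullbacks meeting $L$.}

By compactness of the space of rays, there is a Jordan disk $L\subset D_1\Subset D_0$ such that an arc $f^j(L)$ stays in $D_0$ once it has met $\overline{D_1}$. Fix a large $n$. Choose a neighborhood $D_2\Subset D_1$ of $L$ such that $\nu_j\geq n$ whenever $f^j(L)$ meets $\overline{D_2}$.

Let $\mathcal G$ be the set of branches $g$ of $f^{-N}$ on $D_0$ with $N\geq1$, $\nu_N\geq n$ and $g(\overline{D_1})\cap L\neq\emptyset$. If $n$ is large, they all satisfy $N>n_*$ and $g(\overline{D_1})\subset D_1$. Let $K$ be the smallest compact set containing $D_2$ and invariant under $\mathcal G$. All but finitely many $g(K)$ lie in $D_2$, so $K=\overline{D_2}\cup\bigcup_{g\in\mathcal G}g(K)$.

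We claim that $\nu_j\geq n$ whenever $f^j(L)$ meets $K$. Otherwise take such a $j$ with $\nu_j<n$ minimal. Then $f^j(L)$ meets $g(K)$ for some $g\in\mathcal G$, of generation $N$ say, and $f^{j+N}(L)$ meets $K$. By the choice of $D_1$, the set $g(D_0)$ contains $y_{j-1}$ and an end of $L$. By \eqref{close} and \eqref{ultra},
$$\nu_j\geq N+\nu(\xi_N,\xi_{N+j})\geq N-n_*+\min\{\nu_N,\nu_{N+j}\}>\nu_j .$$
This contradiction proves the claim. Hence every proper pullback of $K$ that meets $L$ comes from $\mathcal G$, and lies in $K$.

\emph{Step 2.} Take a Jordan disk $D_3\supset L$ so thin that every pullback of $K$ meeting $D_3$ either meets $L$ or lies in $D_2$. In both cases it lies in $K$. Let $\mathcal K_m$ be the component of $\bigcup_{j\leq m}f^{-j}(D_3)$ containing $L$.

We show by induction that $\mathcal K_m\subset K$. The set $\mathcal K_m$ is the union of $D_3$ and the components $C$ of $\bigcup_{1\leq j\leq m}f^{-j}(D_3)$ that meet $D_3$. If $j$ is the least generation occurring in $C$, then $f^j(C)\subset\mathcal K_{m-j}\subset K$. So $C$ lies in a pullback of $K$ meeting $D_3$, and $C\subset K$.

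The domain $\mathcal K=\bigcup\mathcal K_m$ is the union of $D_3$ and a null sequence of contracted copies $g(\mathcal K)$, each meeting $D_3$. Iterating this decomposition on the finitely many large copies, we write $\mathcal K$ as a finite union of connected sets of arbitrarily small diameter. Hence $\overline{\mathcal K}$ is locally connected.

Let $\Omega$ be the complementary component of $\overline{\mathcal K}$ containing the exterior of $D_1$. The component $V$ of $\widehat{\mathbb C}\setminus\overline\Omega$ containing $\mathcal K$ is a Jordan disk \cite[Ch.~VI]{Wh}, and $\partial V\subset\partial\mathcal K$. Each proper pullback $g(\mathcal K)$ lies in $\mathcal K$ or is disjoint from it, so it avoids $\partial V$. If it lies in $V$, then so does $g(V)$. Otherwise $g(\partial V)$ avoids $V$, and $g(V)$ is disjoint from $V$ because it is too small to contain it. So $V$ is nice.
\end{proof}

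The pullbacks of $h_\lambda(V)$ under $f_\lambda$ are the \emph{puzzle pieces}, and their generation is their \emph{depth}. If $y_{n-1}\in V$, then by Lemma \ref{surgery}(3) we can lower the base until $L$ lies in a critical piece of depth $n$. Taking $N$ inside this piece, we see that all pieces of depth at most $n$ are Jordan disks, and that $h_\lambda$ transports them, with their dynamics, over a sector. In this sense there is one infinite nest of critical pieces, any finite part of which is defined near $(t_0,0)$.

The puzzle is \emph{aperiodic}: for each $j\geq1$ there is $i$ such that $y_i$ and $y_{i+j}$ lie in different components of $\bigcup_nf^{-n}(V)$. This follows from \eqref{close}, since $\nu_j<\infty$. In particular, each $y_j$ is omitted by some critical piece.

\begin{lem}
Some critical piece $Q_0$ is strictly nice.
\end{lem}

\begin{proof}
Work with $t=t_0$, with $s$ small, and with a thin tube. Fix $k$ with $y_k\in V$, and a critical piece $W$ omitting $y_0,\dots,y_{k-1}$.

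For $f_\lambda$, the tube is a thin neighborhood of the two gradient segments arriving at $c$. Below some level independent of $s$, it lies in $W$. Above that level it misses all sufficiently deep pieces. Hence, if $W'$ is a deep piece containing $h_\lambda(y)$, the sets $f_\lambda^i(W')$ with $i<k$ avoid the tube. So $h_\lambda^{-1}(W')$ lies in a pullback of $V$ of generation $k$.

As $k$ is arbitrary, $h_\lambda^{-1}$ takes the deep critical pieces arbitrarily close to $L$. For each fixed $r\geq1$, it takes their $r$-th images arbitrarily close to $y_{r-1}$.

Now take a critical piece $W\Subset V$, of depth $m$, and a critical pullback $Q_0$ of $W$ of large generation $l$. Suppose $z\in\partial Q_0$ and $f_\lambda^r(z)\in\overline{Q_0}$ with $r\geq1$. Then $f_\lambda^{l+r}(z)\in V$ while $f_\lambda^{l+m}(z)\in\partial V$, so $r<m$. For large $l$ this is excluded by the previous paragraph.
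\end{proof}

From now on, pieces are pullbacks of $Q_0$. Distinct nested pieces are then compactly nested. We use a variant of the nest of Kahn and Lyubich \cite{KL2}.

Given $Q_n$, let $f^r:P_n\to Q_n$ be the critical branch of the first return map. By aperiodicity there is a least $m\geq1$ with $f^{mr}(c)\notin P_n$. This point lies in a non-critical return domain of $Q_n$. Let $Q_{n+1}\Subset P_n$ be the critical pullback of that domain under $f^{mr}$. No intermediate pullback is critical, so an iterate $f^{r_{n+1}}:Q_{n+1}\to Q_n$ has degree two.

Any return to $Q_{n+1}$ takes at least $r_{n+1}$ steps, and $r_{n+1}$ comprises at least two returns to $Q_n$. Therefore $r_{n+1}\geq2r_n$, and the depth $d_n$ of $Q_n$ satisfies
\begin{equation}\label{times}
d_n=r_1+\dots+r_n\leq2r_n .
\end{equation}
A first landing domain of $P_n$ extends to a univalent pullback of $Q_n$, since every proper critical pullback of $Q_n$ lies in $P_n$. Finally, we lower the base so that $L\subset P_1$.

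\section{A priori bounds}\label{s5}

A \emph{couple} is a pair of domains $L\subset U\Subset U'$ with the following properties. The domain $U'$ is simply connected and lies in a closed Jordan disk avoiding $\Pi$. For some connected neighborhood $N\subset U$ of $L$, every proper pullback of $U'$ that meets $N$ lies in $U$.

Construct $h_\lambda$ with this $N$. Let $\cp_\lambda(U,U')$ be the modulus of the family of curves joining $h_\lambda(\overline U)$ to the complement of $h_\lambda(U')$. For Jordan disks it equals $1/\md h_\lambda(U'\setminus\overline U)$. Our goal is to find a couple for which it is bounded on a sector.

Call a pullback of $U'$ of generation $n$ \emph{good} if its images under $f^0,\dots,f^{n-1}$ avoid $N$. Let $U_i'$ be the good pullbacks, with $U_0'=U'$, and let $U_i\subset U_i'$ correspond to $U$. Each pair $(h_\lambda U_i,h_\lambda U_i')$ is conformally equivalent to $(h_\lambda U,h_\lambda U')$. A pullback of $U'$ that is not good lies in a pullback of $U$ of smaller generation. By induction, the $U_i$ cover all pullbacks of $N$.

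\begin{lem}\label{trans}
Let $K_0,K_1$ be disjoint compact sets, and let $\chi\in W^{1,2}$ be continuous with $\chi=j$ on $K_j$. Consider the indices $i$ with $U_i\not\subset K_0\cup K_1$, and assume that none of these $U_i'$ meets both $K_0$ and $K_1$. Then the family of curves joining $h_\lambda(K_0)$ to $h_\lambda(K_1)$ has modulus at most
$$25\Big(\int|\nabla\chi|^2+\cp_\lambda(U,U')\sum_i\osc(\chi,U_i')^2\Big).$$
\end{lem}

\begin{proof}
Write $h=h_\lambda$ and $w_i=\osc(\chi,U_i')$. Let $\rho_i$ be the extremal metric of $(hU_i,hU_i')$, normalized so that crossing curves have length at least one. Let $\rho_*$ be $|\nabla(\chi\circ h^{-1})|$ outside all the $hU_i$, and zero on them. Put $\rho=\max\{\rho_*,\sup_iw_i\rho_i\}$. As $h$ has no dilatation outside the $U_i$, the area of $\rho$ is at most the quantity in parentheses.

Consider a joining curve that meets $h(K_0\cup K_1)$ only at its ends, and on which $\chi\circ h^{-1}$ is absolutely continuous. Up to a set of measure at most $\int\rho_*$, the interval $[0,1]$ is covered by those intervals $\chi(U_i')$ for which the curve meets $hU_i$. By Vitali's lemma, a disjoint subfamily has at least one fifth of the measure of their union. The corresponding $U_i'$ are disjoint, and the curve crosses each $h(U_i'\setminus U_i)$.

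Apply this to the complete curve, counting $\rho_*$ only outside the selected $hU_i'$, whose values of $\chi$ are already covered. We get $\int\rho\geq1/5$.
\end{proof}

\begin{pro}\label{nonrec}
In the non-recurrent case there are a disk $V$ avoiding the orbit of $y$ and a couple with $U'\Subset V$, such that $\cp_\lambda(U,U')$ is bounded on a sector.
\end{pro}

\begin{proof}
The closure of $\bigcup_{j\geq1}f^j(L)$ avoids $L$, since a limit ray meeting $L$ would land at $x^\pm$. Choose Jordan disks $L\subset U'\Subset V$ avoiding this set and $\Pi$. The proper pullbacks of $V$ are univalent and avoid $L$. So every thin neighborhood $U$ of $L$ gives a couple. By Koebe's theorem, $\diam U_i'\leq C\,{\rm dist}(U_i',x^\pm)$ for $i\neq0$. Moreover the $U_i'$ contain pairwise disjoint disks of comparable size, namely pullbacks of a small disk around $c$.

Let $\chi_\pm$ be the logarithmic cutoff equal to $1$ on $B(x^\pm,r)$ and to $0$ outside $B(x^\pm,\sqrt r)$. Comparing with an integral over the disjoint disks gives
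$$\sum_{i\neq0}\osc(\chi_\pm,U_i')^2\leq \frac{C}{|\log r|}.$$
Let $\zeta$ be a smooth cutoff equal to $1$ near the part of $L$ outside the disks $B(x^\pm,r/2)$. Take its support so thin that it meets no proper pullback of $U'$. Put $\chi=\max\{\chi_+,\chi_-,\zeta\}$, and take a thin $U$ on which $\chi=1$. For small $r$, Lemma \ref{trans} gives $\cp_\lambda(U,U')\leq C+\frac12\cp_\lambda(U,U')$.
\end{proof}

In the recurrent case we use the following theorem.

\begin{thm}[Covering Lemma \cite{KL1}]
Let $A\Subset A'\Subset Q$ and $B\Subset B'\Subset Q'$ be topological disks, and let $g:(Q,A',A)\to(Q',B',B)$ be a branched covering of the respective disks, of degree $D$ on $Q$ and $d$ on $A'$. Let $0<\eta\leq1$. If $\md(B'\setminus B)>\eta\md(Q\setminus A)$ and $\md(Q\setminus A)<\eps(\eta,D)$, then
$$\md(Q'\setminus B)<C\eta^{-1}d^2\md(Q\setminus A),$$
where $C$ is an absolute constant.
\end{thm}

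\begin{pro}\label{rec}
In the recurrent case, $\cp_\lambda(P_1,Q_1)$ is bounded on a sector.
\end{pro}

\begin{proof}
Let $m_n(\lambda)$ be the modulus of $Q_n\setminus\overline{P_n}$ for $f_\lambda$. The piece $f^{r_{n+1}}(P_{n+1})$ lies in a first landing domain of $P_n$, whose univalent extension lies in $Q_n$. Hence $m_{n+1}\geq m_n/2$. So if the statement fails, there is a sequence $(t,s)\to(t_0,0)$ along which $m_0\to0$. Passing to a subsequence, we get limits
$$\mu_n=\lim m_n/m_0\in(0,\infty].$$

\textbf{Step 1: the sequence $(\mu_n)$ is bounded.}
Denote by $P_0^*,Q_0^*$ the pieces of the present base map. Fix a smooth function $\chi_*$ equal to $1$ near $\overline{P_0^*}$ and to $0$ near the complement of $Q_0^*$. Let $M<\infty$ be the sum of the squares of its oscillations on all pullbacks of $Q_0^*$, each counted with its degree.

Fix $n\geq1$ and lower the base until $L\subset P_n$. The old and new base maps lie on the same parameter ray. They are therefore conjugate by the quasiconformal stretching $S$, which preserves angles and multiplies levels by a constant. It maps the old $L$ to the new one, and it agrees on $J$ with the holomorphic motion. Put $\hat P=S(P_0^*)$ and $\hat Q=S(Q_0^*)$. These nice domains contain the same Julia points as $P_0$ and $Q_0$, respectively, and the same holds for their closures.

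Let $U$ and $U'$ be the components of $P_n\cap\hat P$ and $Q_n\cap\hat Q$ containing $L$. A proper pullback of $U'$ meeting $U$ lies in $P_n$ and in $\hat P$. So $(U,U')$ is a couple.

A pullback of $N$ meeting $Q_n$ lies in $Q_n\subset P_0$. It contains Julia points, so it meets $\hat P$, and hence lies in $\hat P$. Thus $h_\lambda$ has no dilatation on $Q_n\setminus\hat P$. Take the minimum of the potential of $(h_\lambda P_n,h_\lambda Q_n)$ and of a fixed cutoff for $(\hat P,\hat Q)$ transported by $h_\lambda$. This gives
\begin{equation}\label{cap}
\cp_\lambda(U,U')\leq1/m_n(\lambda)+C_n .
\end{equation}

Let $K_1=\overline{P_0}$ and $K_0=\widehat{\mathbb C}\setminus Q_0$. For $i\neq0$, the set $U_i'$ contains Julia points, lies compactly in a proper pullback of $Q_0$, and lies in a proper pullback of $\hat Q$. So if its closure meets $K_1$, it lies in $P_0$ and in $\hat P$. If its closure meets $K_0$, it is disjoint from $Q_0$ and from $\hat Q$.

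Consequently $\chi_*\circ S^{-1}=j$ near $K_j\cap\Xi$, where $\Xi$ is the compact set $J\cup\bigcup_{i\neq0}\overline{U_i'}$. Modify $\chi_*\circ S^{-1}$ away from $\Xi$ to a function $\chi$ equal to $j$ on all of $K_j$. Its energy depends on $n$, but $\sum_{i\neq0}\osc(\chi,U_i')^2\leq M$. Lemma \ref{trans} and \eqref{cap} give
$$\frac1{m_0}\leq C_n'+\frac{25M}{m_n}.$$
Multiplying by $m_0$ and passing to the limit, we get $\mu_n\leq25M$.

\textbf{Step 2: the sequence $(\mu_n)$ is unbounded.}
For $n\geq3$ consider $g=f^{d_n}:Q_n\to Q_0$. The piece $P_n$ is mapped onto $Q_{n-1}$ in at least $2r_n\geq d_n$ steps. So $g(P_n)$ lies in a first landing domain $B$ of $P_{n-2}$. Let $B'$ be its univalent extension onto $Q_{n-2}$. Let $A\supset P_n$ and $A'$ be the critical components of $g^{-1}(B)$ and $g^{-1}(B')$.

The map $Q_n\to Q_{n-2}$ has degree four. During the remaining $d_{n-2}$ steps, the images of $A'$ are critical at most twice, by \eqref{times}. Hence $g$ has degree at most $16$ on $A'$.

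The first landing domains of $P_0,\dots,P_{n-2}$ containing $B$, with their univalent extensions, give disjoint annuli around $B$ in $Q_0$. So
$$\md(Q_0\setminus B)\geq m_0+\dots+m_{n-2},\qquad \md(B'\setminus B)=m_{n-2},\qquad \md(Q_n\setminus A)\leq m_n .$$
By Step 1, $m_n\to0$ along our sequence. The Covering Lemma therefore applies with $\eta=\min\{1,\mu_{n-2}/2\mu_n\}$, and yields
$$\mu_0+\dots+\mu_{n-2}\leq C\mu_n\max\{1,\mu_n/\mu_{n-2}\}$$
with an absolute constant $C$. Since $\mu_0=1$, we get $\mu_n\geq\min\{1/C,\sqrt{\mu_{n-2}/C}\}$, and hence $\liminf\mu_n>0$. So the left side tends to infinity, while the right side is bounded by Step 1. This is a contradiction.
\end{proof}

\section{Rigidity via puzzles}\label{s6}

In the recurrent case put $V=P_0$ and $(U,U')=(P_1,Q_1)$. In the other case take $V,U,U'$ from Proposition \ref{nonrec}. Let $Y$ be the compact set of points whose orbits under the base map avoid $V$.

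\begin{lem}\label{motion}
The maps $h_\lambda|_Y$ extend to a holomorphic motion over a whole sector $\Sigma$. Suppose $\lambda_k\in\Sigma$ and $\lambda_k\to\lambda_0$. Then, after passing to a subsequence, there are a disk $\mathcal N\ni\lambda_0$ and injections $H_\lambda:Y\to\widehat{\mathbb C}\setminus\{c_\lambda\}$, holomorphic in $\lambda\in\mathcal N$, such that:
\begin{enumerate}
\item $H_\lambda\circ f=f_\lambda\circ H_\lambda$, and $H_\lambda(Y\cap J)$ is a hyperbolic set.
\item $H_\lambda=h_\lambda|_Y$ on the component of $\{(t,s)\in\Sigma:\lambda(t,s)\in\mathcal N\}$ containing $\lambda_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $O$ be a small forward invariant neighborhood of $\Pi$. It moves by B\"ottcher coordinates. Choose $\delta_1$ so small that, for $z\in Y\setminus O$, all pullbacks of $B(z,\delta_1)$ along orbits in $Y$ are univalent and avoid $U'$.

The sets $\overline{U_i'}$ form a null sequence disjoint from $Y$. So for small $\delta_2$, none of them meets both $\overline B(z,2\delta_2)$ and the complement of $B(z,\delta_1/2)$. Apply Lemma \ref{trans} at finitely many centers, together with the bounds of Section \ref{s5}. We get
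$$\md h_\lambda\big(B(z,\delta_1)\setminus\overline B(z,\delta_2)\big)\geq m>0\qquad(z\in Y\setminus O,\ \lambda\in\Sigma).$$

Both complementary components of this annulus have diameter bounded below. Indeed, for the base map each contains a closed disk in the Fatou set that avoids all leaves, and finitely many such disks suffice. If $\Sigma$ is narrow, a fixed iterate of $f_\lambda$ maps the image of such a disk onto a set that is fixed in B\"ottcher coordinates. These iterates are equicontinuous because $\overline\HH$ is compact.

Hence $h_\lambda(B(z,\delta_1))$ contains a disk of definite radius around $h_\lambda(z)$. All inverse branches along $h_\lambda(Y)$ are univalent on this disk. The image of a branch of generation $n$ is surrounded by a number of disjoint annuli of modulus at least $m$ that grows linearly in $n$. So these branches contract exponentially, uniformly in $\lambda$.

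The same annuli show that the $h_\lambda$ are equicontinuous at each point of $Y\cap J$. At the other points of $Y$ they are equicontinuous because they preserve B\"ottcher coordinates.

By the usual shadowing argument for expanding sets, each $h_\lambda|_Y$ now continues to an equivariant holomorphic motion, avoiding $c$, over a parameter disk of uniform radius. So analytic continuation in $\Sigma$ is unobstructed. The motions over $\mathcal N$ that come from the $\lambda_k$ are equicontinuous. Two of them coincide if they are uniformly close, by expansion and because B\"ottcher coordinates have finitely many determinations. So a subsequence is constant.
\end{proof}

We use the following special case of the rigidity theorem for dynamically natural box mappings.

\begin{thm}[\cite{KS,CDKS}]\label{box}
Let $V$ be a Jordan disk, and let $\mathcal U$ be a union of Jordan disks $U\Subset V$ with disjoint closures. Let $F:\mathcal U\to V$ be holomorphic and proper on each $U$, with one critical point. Assume:
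\begin{enumerate}
\item[(a)] no iterate has a polynomial-like restriction with connected Julia set;
\item[(b)] $\inf_U\md(V\setminus\overline U)>0$;
\item[(c)] the non-escaping points whose orbits avoid some critical puzzle piece have zero area;
\item[(d)] every puzzle piece contains an open set of escaping points.
\end{enumerate}
Then the non-escaping set carries no invariant line field. Let $\tilde F:\tilde{\mathcal U}\to\tilde V$ be another such map. Let $H$ be a quasiconformal map of the plane taking $(V,\mathcal U)$ to $(\tilde V,\tilde{\mathcal U})$ and conjugating $F$ to $\tilde F$ on each $\partial U$. If $F$ and $\tilde F$ are combinatorially equivalent with respect to $H$, then they are conjugate by a quasiconformal map equal to $H$ on $V\setminus\mathcal U$.
\end{thm}

Here combinatorial equivalence means that $H$ induces a correspondence between the puzzles at every depth, under which the critical orbits visit corresponding pieces.

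\begin{proof}[Proof of Theorem \ref{limit} for non-periodic $t_0$]
Suppose two sequences tending to $(t_0,0)$ give different limits, one of which is $\lambda_0$. Join their terms by segments in $\Sigma$. Stop the images of these segments when they leave a small closed disk around $\lambda_0$ in $\mathcal N$. A subsequence of these arcs converges to a non-degenerate continuum $E\subset\mathcal N$, and $H_\lambda=h_\lambda|_Y$ on the arcs.

\emph{Non-recurrent case.} Here $y\in Y$. By Lemma \ref{surgery}(3) and equicontinuity at $y$, we have $v_\lambda=H_\lambda(y)$ on $E$, and hence on all of $\mathcal N$. This is impossible because $\mathcal N$ meets $\HH$.

\emph{Recurrent case.} Extend the motion to the sphere. Let $V_j$ be the component of $\widehat{\mathbb C}\setminus Y$ containing $y_j$. By Lemma \ref{surgery}(3), $f_\lambda^j(v_\lambda)\in H_\lambda(\overline{V_j})$ for $\lambda\in E$. This point is not on the boundary, because $V$ is strictly nice and $V_j=V$ infinitely often. So the critical itinerary is constant on $E$, and it is aperiodic.

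For $\lambda\in E$, the first return map $F_\lambda$ to $V=P_0$ satisfies the hypotheses of Theorem \ref{box}. Condition (a) follows from aperiodicity. Condition (b) holds because each branch extends inside $P_0$ to a map onto $Q_0$ of degree at most two. Condition (d) holds because $V$ meets the basin of $\CC$. For (c), a point as in that condition has infinitely many neighborhoods mapped onto $(Q_0,P_0)$ with bounded degree. They shrink, and by (d) and bounded distortion the point is not a density point of the non-escaping set.

Replace $E$ by a subcontinuum lying in a disk on which $v_\lambda\notin H_\lambda(Y)$. Over this disk $f^{-1}(Y)$ also moves holomorphically, and \cite{Sl} gives a map $H$ between any two parameters of $E$. For each $n$, the two parameters are joined by a path near $E$ along which the first $n$ critical iterates avoid $H_\lambda(Y)$. Along this path the puzzle moves by an isotopy, up to a depth tending to infinity with $n$. So the two return maps are combinatorially equivalent with respect to $H$.

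Lift the conjugacy of Theorem \ref{box} to the first landing domains of $V$, and complete it by $H$ on the rest of the sphere. By the Bers--Rickman gluing lemma, we get a quasiconformal conjugacy between the two rational maps. It is conformal near $\Pi$, hence on the attracting basins. Every other orbit falls either into the hyperbolic set $H_\lambda(Y\cap J)$, which has zero area, or into the non-escaping set of $F_\lambda$, which carries no invariant line field. So the conjugacy is a M\"obius map.

Thus the holomorphic map from $\Lambda$ to moduli space is constant on $E$, hence constant. This contradicts Definition \ref{family}, so the limit $\lambda_0$ exists.

The above description applies to $\lambda_0$ itself. In the non-recurrent case $c$ falls into a hyperbolic set, so there is no indifferent cycle and no further attracting one. In the recurrent case, a cycle outside $\Pi$ either lies in that hyperbolic set or belongs to $F_{\lambda_0}$. In the latter situation its deep pieces are non-critical by aperiodicity, so it is repelling by the Schwarz lemma.
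\end{proof}

\section{Periodic angles}\label{s7}

Now let $t_0$ be periodic. Let $\theta_0$ be the angle of the ray running into $c$, and let $n$ be its period. In this section rays stop at saddles.

\subsection{The parabolic map}
Let $\lambda_0$ be an accumulation point of $\lambda(t_0,s)$ as $s\to0$. The ray of angle $\theta_0$ for $f_{\lambda_0}$ lands at a repelling or parabolic point. If the point were repelling, this ray would avoid $c$ for all nearby parameters. So $f_{\lambda_0}^n$ has a multiple fixed point. Such parameters are isolated, so $\lambda(t_0,s)\to\lambda_0$. By normality, $\lambda(t,s)\to\lambda_0$ in every cone $|t-t_0|\leq Cs$. It remains to control tangential approach.

Put $f=f_{\lambda_0}$ and $F_\lambda=f_\lambda^n$, and let $Z$ be the parabolic cycle. Its immediate basin is a single cycle $B_0\ni c,B_1,\dots,B_{n-1}$, and $F$ has degree two on each $B_j$. Let $z_j\in Z$ be the parabolic point of $B_j$.

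Each Fatou component contains at most one critical value, and all are disks. So the Julia set is connected, and it is locally connected by \cite{TY}. In particular, the Fatou components form a null sequence, and the landing point $e(\theta)$ of a ray depends continuously on $\theta\in\mathbb T$.

The prime ends of periodic components lying over $Z$ form a compact set, mapped injectively by expansive circle maps. So there are finitely many of them. The map $F$ fixes each one, since it preserves their cyclic order and fixes the petals. Three facts follow.
\begin{itemize}
\item The set $\Theta=e^{-1}(Z)$ is finite. Each of its cycles has one ray in each repelling petal.
\item Each $B_j$ has only one prime end over $Z$, since the doubling map has only one fixed point.
\item The closure of a non-periodic component avoids $Z$, since $f$ is locally injective on $Z$.
\end{itemize}
Let $z'\in\partial B_0$ correspond to $z_0$ under the deck involution of $f:B_0\to B_1$. It is the only point of $f^{-1}(Z)\setminus Z$ at which an attracting petal lifts into a periodic component.

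\begin{lem}\label{bounded}
Let $W$ be a closed Jordan disk avoiding $\Pi\cup Z$. Let $\psi:\mathbb C\to\widehat{\mathbb C}$ be the Fatou parameterization of a repelling petal, and let $K\subset\mathbb C$ be compact.
\begin{enumerate}
\item The diameters of the pullbacks of $W$ tend to zero.
\item Consider the components of $\psi^{-1}(f^{-j}W)$ for $j\geq0$, and the components of the $\psi$-preimage of the parabolic basin other than the two containing half-planes. Those that meet $K$ have bounded union.
\item A connected subset of $B_j$ of bounded diameter in the attracting Fatou coordinate has bounded hyperbolic diameter.
\end{enumerate}
\end{lem}

\begin{proof}
A slightly larger disk than $W$ contains only finitely many postcritical points, so its pullbacks are disks of bounded degree. Thus (1) is the Shrinking Lemma \cite{LM}. Similarly, the attracting Fatou coordinate has bounded degree on the components over a disk of given radius, which gives (3).

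For (2), translate $K$ far to the left, so that $\psi(K)$ is close to $Z$. A point of $B_j$ close to $Z$ is close to the parabolic prime end, so it is joined to the attracting petal by a short path in $B_j$. Its lift therefore lies in one of the two half-plane components.

Every other set under consideration is now mapped by $\psi$ into a pullback of $W$, or into a non-periodic component, of high generation. This set and all its further pullbacks are small, and its closure avoids $Z$. So it is compactly contained in the repelling petal. These sets form a null sequence, which gives (2).
\end{proof}

\subsection{Parabolic implosion}
We recall the standard theory \cite{La,Sh}; see \cite{Ka} for several petals, and \cite{LP} for the resulting limits of periodic rays. Let $\mathcal X$ be the quotient of the repelling petals by $f$, with its two ends added. Let $\mathcal E^\pm$ be the components of the projection of the parabolic basin around the ends.

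Let $\lambda_k\to\lambda_0$ in $\overline\HH\setminus\{\lambda_0\}$. The cycles born from $Z$ are not attracting, so by the index formula the real parts of their indices are bounded. Hence a subsequence converges to a Lavaurs map, whose \emph{phase} lies in a compact set independent of the sequence.

Explicitly, each attracting petal is joined to an adjacent repelling petal by a \emph{gate}, in which orbits spend a long time near $Z$. In the limit, the gates identify the attracting cylinder with $\mathcal X$. Let $\bar v\in\mathcal X$ be the image of $v$. The limit return map $\mathcal R:\mathcal E^+\cup\mathcal E^-\to\mathcal X$ fixes the ends and is locally injective there. It is a covering over the complement of the ends and $\bar v$. The perturbed return maps converge to $\mathcal R$ locally uniformly, ends included. Away from $Z$, the orbits realizing them converge to $f$-orbits in the immediate basin.

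A \emph{passage} is a backward trip from a repelling petal, through a gate, and across the immediate basin.

The \emph{cone} at $\theta\in\Theta$ consists of the points with B\"ottcher coordinate $e^{-\sigma+2\pi i\theta'}$, where $|\theta'-\theta|\leq\sigma$ and $\sigma$ is small. For $\theta'$ near $\theta$, the \emph{tail} of the ray of angle $\theta'$ is its part with $\sigma\leq|\theta'-\theta|$. The cones project to disjoint closed annuli in $\mathcal X$, called \emph{bands}, one for each cycle in $\Theta$. Each band separates $\mathcal E^+$ from $\mathcal E^-$. Let $\Gamma_0$ be the band of $\theta_0$.

Call a phase \emph{admissible} if $\bar v$ avoids the wider bands given by $|\theta'-\theta|<\frac32\sigma$. For such a phase and a band $\Gamma$, let $\Delta_\Gamma$ be the closed disk formed by $\Gamma$ and its complementary component not containing $\bar v$. The branch of $\mathcal R^{-1}$ fixing the end in $\Delta_\Gamma$ is univalent near $\Delta_\Gamma$, and maps it into the set $\mathcal E^\pm\subset\Delta_\Gamma$. The corresponding $f$-orbits fill a \emph{sepal} in each $B_j$, and these sepals avoid $v$.

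A \emph{lobe} is a closed Jordan disk that lies in a component of the parabolic basin, except for one boundary point. The admissible phases form a compact set. So the sepals in $B_j$, for all admissible phases together, accumulate on the circle of prime ends only at the parabolic one. Any bounded hyperbolic neighborhood of them is therefore contained in a lobe at $z_j$.

\subsection{Traps}
We attach to each $\theta\notin\Theta$ a full continuum $E(\theta)\ni e(\theta)$ avoiding $\Pi\cup Z$. If $\theta$ never falls into $\Theta$, then $E(\theta)=\{e(\theta)\}$. If $\tau\theta\in\Theta$, then $E(\theta)$ is a bouquet of lobes at $e(\theta)$, one for each lifted attracting petal; the lobes are chosen below. The remaining $E(\theta)$ are obtained by pulling back. Let $K'$ denote the lobe in $B_0$ at $z'$.

On each side of each $\theta\in\Theta$, choose a closed fundamental arc $I$ for $\tau^n$. Call $I$ \emph{inner} if another ray of $\Theta$ lies on that side in the same repelling petal.

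Lift by $\psi$ the closed tails with angles in $I$, and the sets $E(\theta')$ with $\theta'\in I$. By Lemma \ref{bounded}(2), applied twice, they lie in the interior of a bounded disk that depends on no lobe except $K'$. If $I$ is inner, this disk is independent of $K'$ too. Indeed, these sets then lie between two lifted rays, and cannot meet the half-plane components. Replacing $I$ by a preimage closer to $\theta$ translates the disk. So we may regard it as a closed Jordan disk $W_I$ in the repelling petal.

We now make our choices in the following order.
\begin{enumerate}
\item Choose $W_I$ for the inner arcs.
\item Choose $K'$ to contain the lifts at $z'$ of all sepals in $B_1$, together with all connected sets meeting them whose Fatou diameter is at most that of an inner $W_I$. This is possible by Lemma \ref{bounded}(3).
\item Choose $W_I$ for the other fundamental arcs.
\item Choose lobes $K_j$ in $B_j$ at $z_j$ that contain all sepals, together with all connected sets meeting them whose Fatou diameter is at most that of some $W_I$. The lobes other than $K'$ in the bouquets are the lifts of the $K_j$.
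\end{enumerate}

Let $\mathbb T'$ be $\mathbb T$ minus the open arcs around $\Theta$ that lie between the fundamental arcs. The sets $E(\theta)$ form a null sequence by Lemma \ref{bounded}(1). So we can cover the rest of $\mathbb T'$ by finitely many closed arcs $I$, each with a closed Jordan disk $W_I$ avoiding $\Pi\cup Z$ and containing all $E(\theta)$, $\theta\in I$, in its interior. For such an arc, the \emph{tail} of a ray is its part below a level so low that the tails for $f$ lie in the interior of $W_I$.

Suppose $t$ is close to $t_0$ and $s\leq|t-t_0|/2$. Choose $m$ such that the ray through $F_\lambda^m(c)$ has its angle in a fundamental arc $I_0$ at $\theta_0$. Let $\beta(\lambda)$ be the tail of this ray, up to the point $F_\lambda^m(c)$.

\begin{lem}\label{trap}
Suppose that $t_k\to t_0$, $\lambda_k\to\lambda_0$ and $\beta(\lambda_k)\subset W_{I_0}$. Then for large $k$, the arc $\beta(\lambda_k)$ lies in the interior of $W_{I_0}$, and the $F_{\lambda_k}$-orbit from $c$ to $F_{\lambda_k}^m(c)$ crosses a gate only once.
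\end{lem}

\begin{proof}
We pass freely to subsequences.

\textbf{Step 1: the phase is admissible.} Otherwise the orbit of $c$ comes out of its first gate at a definite level. This cannot happen much later than time $m$, since $F_{\lambda_k}^m(c)\in W_{I_0}$. It cannot happen much earlier, since the level at time $m$ is bounded. So $F_{\lambda_k}^m(c)$ converges to a point of $W_{I_0}$ that projects to $\bar v$, and thus lies in one of the wider cones. But its coordinates satisfy $\theta'\in I_0$ and $|\theta'-\theta_0|\geq2\sigma$, a contradiction.

\textbf{Step 2: rays with angles near $\Theta$.} Consider rays of $f_{\lambda_k}$ whose angles tend to $\theta\in\Theta$, and let $\Gamma$ be the band of $\theta$. Assume that when the angle is iterated into a fundamental arc $I$, the image of the tail, if there is one, lies in $W_I$.

The part of the ray in the cone is obtained by pulling back a piece of $\Gamma$. So, apart from an initial portion that converges to the ray of $f$, it accumulates only on $Z$ and on the sepals of $\Delta_\Gamma$.

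The tail is attached to this part. During its first passage it has Fatou diameter at most that of $W_I$, so it stays near the lobes $K_j$. It then arrives in a compact subset of $\mathcal E^\pm\subset\Delta_\Gamma$, and in all later passages it follows the sepals. Thus the rays accumulate only on the ray of $f$ and on the lobes $K_j$ at $e(\theta)$.

Rays do not cross. So the tail can leave the sepals only during its first passage, and only if it lies on the side of $\Gamma$ containing $\bar v$.

\textbf{Step 3: the critical ray.} Apply Step 2 to the ray running into $c$. Since $\bar v\notin\Delta_{\Gamma_0}$, this ray reaches $c$ during its first passage. This proves the second assertion. It also shows that the projection of $\beta$ joins $\Gamma_0$ to $\bar v$ without crossing another ray of $\Theta$. Hence, for each band $\Gamma\neq\Gamma_0$, the side containing $\bar v$ contains $\Gamma_0$, and the fundamental arcs on that side are inner.

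Among the rays of $\Gamma_0$, the one whose first passage enters $B_1$ has angle $\tau\theta_0$. No preimage of this angle lands at $z'$. Otherwise the ray ending at $v$ would lift near $z'$ to a second ray running into $c$, contrary to Lemma \ref{param}.

Now consider rays whose angles tend to $\theta\notin\Theta$, where $\tau\theta\in\Theta$, and whose images are as in Step 2. We claim that they accumulate only on the ray of $f$ and on $E(\theta)$. This is clear if $e(\theta)\neq z'$, since the lobes then lift univalently. If $e(\theta)=z'$, the last two paragraphs show that the image can leave the sepal in $B_1$ only along a tail coming from an inner arc. So the part of the limit in $B_0$ lies in $K'$. By pulling back, the claim extends to every $\theta\notin\Theta$ that falls into $\Theta$.

\textbf{Step 4: all tails are trapped.} We show that for large $k$ and each of our arcs $I$, all tails of $f_{\lambda_k}$ with angles in $I$ stay in the interior of $W_I$. This includes the first assertion.

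Suppose not, and consider the points where tails first leave these interiors. Choose one, $w_k$, whose level exceeds $b^{-1/p}$ times the supremum of their levels. Cut its ray at $w_k$. Then every forward image of this segment whose angle lies in some arc $I'$ has its tail in $W_{I'}$. We may assume that the angles $\theta_k$ tend to $\theta\in I$. The levels of the $w_k$ tend to zero, since above any fixed level the rays converge to the ray of $f$.

If $\theta$ falls into $\Theta$, then Step 3 applies, and the $w_k$ accumulate only on $E(\theta)$. If it does not, there are arbitrarily large $j$ such that $\tau^j\theta_k$ lies in a fixed arc $I'$ along a subsequence. Then the $w_k$ accumulate in the pullback of $W_{I'}$ of generation $j$ containing $e(\theta)$, which is small by Lemma \ref{bounded}(1). In both cases $w_k$ lies in the interior of $W_I$ for some large $k$, a contradiction.
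\end{proof}

\begin{proof}[Proof of Theorem \ref{limit} for periodic $t_0$]
The phases lie in a compact set. So we can fix $r>0$ such that, for all $\lambda\in\overline\HH\setminus\{\lambda_0\}$ near $\lambda_0$, the $F_\lambda$-orbit of $c$ leaves $\overline B(z_0,r)$ after its first gate. The time at which it leaves tends to infinity as $\lambda\to\lambda_0$.

By Lemma \ref{trap}, there are a neighborhood $\mathcal N$ of $\lambda_0$ and an integer $j_1$ with the following property. If $t$ is close to $t_0$, $\lambda\in\mathcal N$ and $\beta(\lambda)\subset W_{I_0}$, then $\beta(\lambda)$ lies in the interior of $W_{I_0}$, and
\begin{equation}\label{stay}
F_\lambda^j(c)\in B(z_0,r)\qquad(j_1\leq j\leq m-j_1).
\end{equation}
For $s=|t-t_0|/2$, the parameter is close to $\lambda_0$ and $\beta$ is close to a compact part of a tail of $f$. So $\beta\subset W_{I_0}$. As $s$ decreases, $\beta$ varies continuously. Hence it remains in $W_{I_0}$, and \eqref{stay} remains true, as long as the parameter stays in $\mathcal N$.

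Suppose that $\lambda(t,s)$ does not tend to $\lambda_0$. Then for every small disk $\mathcal N'\Subset\mathcal N$ around $\lambda_0$, such paths reach $\partial\mathcal N'$ for a sequence $t\to t_0$, along which $m\to\infty$. A limit of their first exit points is a parameter $\lambda\in\overline\HH\cap\partial\mathcal N'$ with $F_\lambda^j(c)\in\overline B(z_0,r)$ for all $j\geq j_1$. For small $\mathcal N'$ this contradicts the choice of $r$.

This completes the proof of Theorem \ref{limit}, and hence of Theorem \ref{main}.
\end{proof}

\end{document}
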